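\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\title{Polynomial and tight bounds for the triangle removal lemma\\ in non-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a triple $(x,y,z)$ in a finite group $G$ a triangle if $xyz=1$. Kr\'al', Serra, and Vena extended Green's arithmetic removal lemma to all finite groups: if three sets span fewer than $\delta|G|^2$ triangles, then deleting $\epsilon|G|$ elements from each destroys them all. The general bound on $1/\delta$ is of tower type. Fox and Lov\'asz showed that a polynomial bound holds in $\F_p^n$.

We settle the corresponding question for three basic non-abelian families. The bound is polynomial in $H^n$ for every fixed finite group $H$, and in the finite simple groups of Lie type of any fixed characteristic. In the symmetric groups it just fails to be polynomial: the best bound valid for all $S_n$ is $\delta=\epsilon^{\Theta(\log\log(1/\epsilon))}$. In each case, the elements deleted from a set depend on that set alone. The proof adapts the random subspace argument of Fox and Lov\'asz, and combines it with small-set expansion of a random walk along abelian subgroups.
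\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $N=|G|$. A \emph{triangle} is a triple $(x,y,z)\in G^3$ with $xyz=1$. We say that \emph{$(\epsilon,\delta)$-removal} holds in $G$ if, whenever $X,Y,Z\subset G$ and $X\times Y\times Z$ has fewer than $\delta N^2$ triangles, they can all be destroyed by deleting at most $\epsilon N$ elements from each set. Green \cite{Green} proved that for each $\epsilon>0$ some $\delta>0$ works in all abelian groups, and Kr\'al', Serra, and Vena \cite{KSV} proved the same for all finite groups. Their argument uses the graph removal lemma, so by a theorem of Fox \cite{Fox} one may take $1/\delta$ to be a tower of height $O(\log(1/\epsilon))$. (Logarithms are natural throughout.)

Green asked for better bounds, and whether $\delta$ can be a power of $\epsilon$. Fox and Lov\'asz \cite{FL} answered this for $\F_p^n$ with $p$ fixed, and found the best exponent. Their idea was to sample a random subspace of dimension $O(\log(1/\delta))$ and to apply there the polynomial method of Croot, Lev, and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG}. Fox, Lov\'asz, and Sauermann \cite{FLS} later obtained a polynomial bound for equations with more variables.

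Green's question makes sense for any family of groups, and much less is known about it in the non-abelian case. The polynomial method bounds the size of a family of disjoint triangles spanning no other triangle. This was carried out for certain nilpotent groups by Petrov \cite{Petrov} and by Blasiak, Church, Cohn, Grochow, and Umans \cite{BCCGU}, and for powers of an arbitrary finite group by Sawin \cite{Sawin}. Such results concern the extreme case $\delta\le 1/N$. If all nontrivial representations of $G$ have degree $N^{\Omega(1)}$, as in simple groups of Lie type of bounded rank, then a polynomial bound follows at once from Gowers's mixing theorem \cite{Gowers}. For groups such as $A_5^n$, $\mathrm{SL}_n(\F_2)$, and $S_n$, we know of no published bound, uniform in $n$, that is better than tower type.

We determine the shape of the bound in all of these groups.

\begin{theorem}\label{main}
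Let $0<\epsilon\le 1/16$. Then $(\epsilon,\delta)$-removal holds in $G$ in each of the following cases.
\begin{enumerate}
\item[(a)] $G$ is a direct product of any number of groups of order at most $M$, and $\delta=\epsilon^{C}$ with $C=C(M)$.
\item[(b)] $G$ is a finite simple group of Lie type in characteristic $p$, and $\delta=\epsilon^{C}$ with $C=C(p)$.
\item[(c)] $G=S_n$, and $\delta=\epsilon^{C\log\log(1/\epsilon)}$ with $C$ an absolute constant.
\end{enumerate}
Moreover, (c) is tight up to the value of $C$. There is an absolute constant $c>0$ such that, for every sufficiently small $\epsilon$, removal with $\delta=\epsilon^{c\log\log(1/\epsilon)}$ fails in some $S_n$.
\end{theorem}

The argument of \cite{FL} does not transfer directly. It needs a random subgroup of order about $\epsilon/\delta$ which, given that it contains one triangle, contains each further triangle with essentially the same probability. The groups above have no such random subgroups. We keep the plan of sampling a small group through a given triangle and taking a union bound over the three vertices. What changes is that each vertex is tested against its own set only. The resulting lemma for abelian groups can be applied in a coset even when that coset is only known to contain a single triangle. It thus lets us move from one triangle to many others along a random abelian subgroup of $G$, and expansion of this walk finishes the proof.

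The expansion estimates use the following known results. Here $\chi$ ranges over the complex irreducible characters, and $c$ and all implied constants are absolute and positive.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(i)] \textup{(Hypercontractivity; see \cite[Chapter 10]{OD}.)} For every $M$ and $0<\rho<1$ there is $1<s<2$ with the following property. On a product of sets of size at most $M$, with the uniform measure, let $N_\rho$ be the operator that independently keeps each coordinate with probability $\rho$ and resamples it otherwise. Then $\langle F,N_\rho F\rangle\le\|F\|_s^2$ for all $F$.
\item[(ii)] Let $G$ be a finite simple group of Lie type in characteristic $p$, and let $D$ be the least degree of a nontrivial irreducible character. Then $G$ has $O(D)$ conjugacy classes \textup{(\cite{FG,LaSe}; see also \cite[Section 3]{BCGPU})} and an elementary abelian $p$-subgroup of order at least $N^{c}$ \textup{\cite[Section 3.3]{GLS}}. If the conjugacy class of $u$ has size $N^{\beta}$, then $|\chi(u)|\le\chi(1)^{1-c\beta}$ \textup{\cite{LT}}.
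\item[(iii)] In $S_n$ we have $\sum_\chi\chi(1)^{-2}=O(1)$ \textup{\cite{LiSh}}. If $n$ is large and $u$ has at most $f$ fixed points, where $1\le f\le n$, then $|\chi(u)|\le\chi(1)^{1-c\log(n/f)/\log n}$ \textup{\cite{MSP}}.
\end{enumerate}
\end{theorem}

The lower bounds on $\delta$ are proved in Section \ref{lower}, and the upper bound for $S_n$ in Section \ref{upper}. The last section treats longer equations and lists what remains open.

\section{Proof of the lower bound}\label{lower}

An \emph{$(\epsilon,\delta)$-cleaning} of $G$ is a rule assigning to each $X\subset G$ a subset $X^\circ\subset X$ such that
\begin{itemize}
\item $|X\setminus X^\circ|\le\epsilon N$, and
\item for all $X,Y,Z\subset G$, each element of the product set $X^\circ Y^\circ Z^\circ$ has at least $\delta N^2$ representations as $xyz$ with $(x,y,z)\in X\times Y\times Z$.
\end{itemize}
We prove the following strengthening of the lower bounds in Theorem \ref{main}.

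\begin{theorem}\label{cleaning}
In each of the cases (a), (b), (c) of Theorem \ref{main}, the group $G$ has an $(\epsilon,\delta)$-cleaning.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{cleaning} implies parts (a)--(c) of Theorem \ref{main}]
If $X\times Y\times Z$ has fewer than $\delta N^2$ triangles, then $1\notin X^\circ Y^\circ Z^\circ$. So it suffices to delete $X\setminus X^\circ$, $Y\setminus Y^\circ$, and $Z\setminus Z^\circ$.
\end{proof}

We begin with abelian groups of bounded exponent. The proof uses the dimension count of \cite{EG}, and the nilpotence of the augmentation ideal as in Petrov \cite{Petrov}. An extension of the removal bound to such groups was anticipated in \cite{FL}. What we need in addition is that $X^\circ$ depends only on $X$.

\begin{lemma}\label{abelian}
For every $r\ge2$ there is a constant $C_r$ such that, for $0<\epsilon\le1/2$, every finite abelian group $A$ of exponent dividing $r$ has an $(\epsilon,\epsilon^{C_r})$-cleaning. These cleanings can be chosen to commute with translations and with group isomorphisms.
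\end{lemma}

\begin{proof}
We write $A$ additively, and first suppose that $r=q$ is a power of a prime $p$. Let
\[
d=\lceil 200q^2\log(60p/\epsilon)\rceil,\qquad K=(\mathbb Z/q\mathbb Z)^d,
\]
and let $\bar u\in\F_p^d$ denote the reduction of $u\in K$ modulo $p$. Call $(u,v,w)\in K^3$ \emph{degenerate} if $u+v+w=0$ and $\bar u,\bar v$ are linearly dependent. The first claim provides random subsets of $K$ that exclude degenerate triples, although each subset on its own gives no special role to $0$.

\begin{claim}\label{masks}
There are jointly distributed random sets $M_1,M_2,M_3\subset K$, each containing $0$, with the following properties.
\begin{enumerate}
\item[(1)] The only degenerate triple in $M_1\times M_2\times M_3$ is $(0,0,0)$.
\item[(2)] Each $M_i$ is distributed as a random set $S_i$ conditioned on $0\in S_i$, where the law of $S_i$ is translation invariant, $\E|S_1|=\E|S_2|=q^d/(6p)$, and $\E|S_3|=p^d/(3p)$.
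\end{enumerate}
\end{claim}

\begin{proof}
Take three independent random sets. The set $D\subset\F_p^d$ contains each point independently with probability $1/(3p)$. The set $E\subset K$ contains each point independently with probability $1/2$. The set $F\subset K$ consists of one uniformly random element from each residue class modulo $p$, chosen independently. Put
\[
S_1=S_2=\{u\in E:\bar u\in D\},\qquad S_3=\{u\in F:\bar u\in D\}.
\]
A line through the origin of $\F_p^d$ contains a nonzero point of $D$ with probability less than $1/3$. Working independently on each line, we can therefore couple three copies $D_1,D_2,D_3$ of $D\cup\{0\}$ so that on every line at most one of them has a nonzero point. Independently of these, let $E_1=E\cup\{0\}$, let $E_2=\{-u:u\notin E\}\cup\{0\}$, and let $E_3$ be $F$ conditioned to contain $0$. The sets $M_i=\{u\in E_i:\bar u\in D_i\}$ satisfy (2).

Let $(u,v,w)\in M_1\times M_2\times M_3$ be degenerate. Then $\bar u,\bar v,\bar w$ lie on one line through the origin, so at most one of them is nonzero. As their sum is zero, all three vanish. Now $w\in E_3$ forces $w=0$, so $v=-u$. By the definition of $E_1$ and $E_2$, this gives $u=v=0$.
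\end{proof}

Identify functions $K\to\F_p$ with elements of the group algebra
\[
\F_p[K]=\F_p[t_1,\dots,t_d]/(t_1^q,\dots,t_d^q),
\]
where $1+t_i$ is the $i$th standard generator of $K$. Let $I_j$ be the span of the monomials of degree at least $j$, and let $m(j)$ be its codimension. Each $I_j$ is an ideal, so it is invariant under translations of $K$. Also $I_jI_k\subset I_{j+k}$, and $I_j=0$ for $j>(q-1)d$. Set
\[
j_1=j_2=\lceil (q-1)d/2-d/20\rceil,\qquad j_3=\lfloor d/10\rfloor+1,
\]
so that $j_1+j_2+j_3>(q-1)d$. Hoeffding's inequality gives $m(j_1)\le e^{-d/(200q^2)}q^d$. Moreover,
\[
m(j_3)\le 4^{d/10}\sum_{\alpha\in\mathbb Z_{\ge0}^d}4^{-\alpha_1-\dots-\alpha_d}=\Big(\frac43\cdot4^{1/10}\Big)^d\le(0.8p)^d.
\]
It follows from the choice of $d$ that
\begin{equation}\label{ratio}
\sum_{i=1}^3\frac{m(j_i)}{\E|S_i|}\le 15p\,e^{-d/(200q^2)}\le\frac{\epsilon}{4}.
\end{equation}

Let $\theta:K\to A$ be a uniformly random homomorphism, independent of the sets $M_i$. Given $X\subset A$, call $x\in X$ \emph{$i$-deep} for $(\theta,M_i)$ if there is $f\in I_{j_i}$ with $f(0)\ne0$ whose support is contained in
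\[
\{u\in M_i:x+\theta(u)\in X\}.
\]

\begin{claim}\label{deep}
For each $i$, we have $\sum_{x\in X}\Pr[x\text{ is not $i$-deep}]\le |A|\,m(j_i)/\E|S_i|$.
\end{claim}

\begin{proof}
Fix $\theta$. For $a\in A$ and an outcome of $S_i$, let $B=\{u\in S_i:a+\theta(u)\in X\}$. The elements of $I_{j_i}$ supported in $B$ form a space of dimension at least $|B|-m(j_i)$. Hence all of them vanish simultaneously at no more than $m(j_i)$ points of $B$. Call these points exceptional.

Since $I_{j_i}$ is translation invariant, $u\in B$ is exceptional exactly when $a+\theta(u)$ is not $i$-deep for $(\theta,S_i-u)$. The event $u\in S_i$ has probability $\E|S_i|/|K|$, and conditioned on it, $S_i-u$ is distributed as $M_i$. Summing over $a\in A$ and $u\in K$, we find that the expected total number of exceptional points equals
\[
\E|S_i|\sum_{x\in X}\Pr[x\text{ is not $i$-deep}\mid\theta].
\]
This total never exceeds $|A|\,m(j_i)$. Averaging over $\theta$ proves the claim.
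\end{proof}

Let $X^\circ$ consist of those $x\in X$ which, for each $i=1,2,3$, are $i$-deep with probability at least $3/4$. This rule commutes with translations and isomorphisms. By Claim \ref{deep} and \eqref{ratio}, we have $|X\setminus X^\circ|\le\epsilon|A|$.

Now let $x\in X^\circ$, $y\in Y^\circ$, and $z\in Z^\circ$. By the union bound, with probability at least $1/4$ the point $x$ is $1$-deep in $X$, the point $y$ is $2$-deep in $Y$, and the point $z$ is $3$-deep in $Z$. Suppose this happens, and let $f_1,f_2,f_3$ be the corresponding functions. Their product in $\F_p[K]$ is zero, and hence
\[
\sum_{u+v+w=0}f_1(u)f_2(v)f_3(w)=0.
\]
The term indexed by $(0,0,0)$ is nonzero, so some other term is nonzero too. By Claim \ref{masks}, its index $(u,v,w)$ is not degenerate, and it satisfies
\begin{equation}\label{hit}
x+\theta(u)\in X,\qquad y+\theta(v)\in Y,\qquad z+\theta(w)\in Z.
\end{equation}
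For a fixed non-degenerate triple with sum zero, $u$ and $v$ belong to a basis of the free module $K$, so $(\theta(u),\theta(v))$ is uniform on $A^2$. The probability of \eqref{hit} is thus $\tau$, where $\tau|A|^2$ is the number of representations of $x+y+z$ from $X\times Y\times Z$. There are at most $q^{2d}$ triples, so $\tau\ge q^{-2d}/4\ge\epsilon^{C_q}$ for a suitable $C_q$.

For general $r$, let $k$ be the number of primes dividing $r$, and write $A=A_1\times\dots\times A_k$ for the primary decomposition. Put $X^{[0]}=X$. Obtain $X^{[i]}$ from $X^{[i-1]}$ by applying the cleaning of $A_i$, with parameter $\epsilon/k$, inside every coset of $A_i$. This is well defined because the cleaning commutes with translations. Let $X^\circ=X^{[k]}$.

Take a triple in $X^{[i]}\times Y^{[i]}\times Z^{[i]}$ and add to it a uniformly random zero-sum triple from $A_i^3$. The result lies in $X^{[i-1]}\times Y^{[i-1]}\times Z^{[i-1]}$ with probability at least $\epsilon^{O_r(1)}$. Doing this for $i=k,\dots,1$ adds, in total, a uniformly random zero-sum triple from $A^3$. This proves the lemma.
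\end{proof}

We return to an arbitrary finite group $G$. Call a random subgroup $A$ of $G$ \emph{$r$-admissible} if it is always abelian of exponent dividing $r$, and its law is invariant under conjugation. It defines an operator on functions $F$ on $G^2$ by
\[
TF(x,y)=\E_A\,\E_{u,v\in A}F(xu,vy).
\]
Norms and inner products on $G^2$ are taken with respect to the uniform probability measure. As $T$ is an average of orthogonal projections, we have $\|TF\|_2^2\le\langle F,TF\rangle$. For $g\in G$, let
\[
W_g(X,Y,Z)=\{(x,y)\in X\times Y:(xy)^{-1}g\in Z\}.
\]
The size of this set is the number of representations of $g$. The next lemma says that, after a few deletions, every surviving representation has many neighbors under $T$.

\begin{lemma}\label{step}
Let $A$ be $r$-admissible and $0<\eta\le1/2$. There is a rule $X\mapsto X'\subset X$ with $|X\setminus X'|\le4\eta N$ such that, for all $X,Y,Z\subset G$ and $g\in G$, the set $W=W_g(X,Y,Z)$ satisfies
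\[
T1_W\ge\eta^{C_r}/4\quad\text{on }W_g(X',Y',Z').
\]
\end{lemma}

\begin{proof}
For an abelian subgroup $B$ of exponent dividing $r$, let
\[
X^B=\{x\in X:1\in(Xx^{-1}\cap B)^\circ\},
\]
where we use the cleaning of $B$ from Lemma \ref{abelian} with parameter $\eta$. That cleaning commutes with translations, so $X^B$ is obtained by cleaning $X$ in each right coset of $B$. Thus $|X\setminus X^B|\le\eta N$. Let $X'$ be the set of $x\in X$ with $\Pr_A[x\notin X^A]\le1/4$. Markov's inequality gives $|X\setminus X'|\le4\eta N$.

Suppose that $x\in X'$, $y\in Y'$, $z\in Z'$, and $xyz=g$. Both $xAx^{-1}$ and $y^{-1}Ay$ have the same law as $A$. So with probability at least $1/4$ we have
\[
x\in X^{xAx^{-1}},\qquad y\in Y^A,\qquad z\in Z^{y^{-1}Ay}.
\]
Since the cleanings commute with isomorphisms, the identity then survives the cleaning of each of the three sets
\[
\{u\in A:xu\in X\},\qquad\{v\in A:vy\in Y\},\qquad\{w\in A:y^{-1}wyz\in Z\}.
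\]
These sets therefore span at least $\eta^{C_r}|A|^2$ triples with $uvw=1$. For each such triple, $(xu)(vy)(y^{-1}wyz)=g$, and so $(xu,vy)\in W$.
\end{proof}

Say that $G$ is \emph{$(r,\Lambda,\phi)$-expanding} if there is an $r$-admissible random subgroup whose operator satisfies
\[
\langle1_W,T1_W\rangle\le e^{-\phi}t\quad\text{for every $W\subset G^2$ of density }t\le e^{-\Lambda}.
\]
In such a group, a sparse set of representations must shrink when we apply Lemma \ref{step}. We repeat this with summable losses, much as points of high degree are pruned in \cite{FL}.

\begin{lemma}\label{iterate}
For every $r\ge 2$ there is a constant $B_r$ with the following property. Let $0<\epsilon\le1/2$ and $\Lambda>0$, and suppose that $G$ is $\big(r,\Lambda+j,B_r\log((j+2)/\epsilon)\big)$-expanding for every integer $j\ge0$. Then $G$ has an $(\epsilon,e^{-\Lambda})$-cleaning.
\end{lemma}

\begin{proof}
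Let $\eta_j=\epsilon/(8(j+1)^2)$ and $\beta_j=\eta_j^{C_r}/4$. Choose $B_r$ so that
\[
B_r\log((j+2)/\epsilon)\ge1+2\log(1/\beta_j)
\]
for all $j$ and $\epsilon$. Let $A_j$ be the random subgroup given by the $j$th hypothesis, and $T_j$ its operator. Put $X_0=X$, and obtain $X_{j+1}$ from $X_j$ by applying Lemma \ref{step} with $A_j$ and $\eta_j$. Define $X^\circ=\bigcap_jX_j$. Then $|X\setminus X^\circ|\le4N\sum_j\eta_j\le\epsilon N$.

Let $g\in X^\circ Y^\circ Z^\circ$, and let $t_j$ be the density of $W_j=W_g(X_j,Y_j,Z_j)$. Every $W_j$ is nonempty, so $t_j\ge N^{-2}$. By Lemma \ref{step},
\[
\beta_j^2t_{j+1}\le\|T_j1_{W_j}\|_2^2\le\langle1_{W_j},T_j1_{W_j}\rangle.
\]
If $t_j\le e^{-\Lambda-j}$, the right side is at most $\beta_j^2t_j/e$, and hence $t_{j+1}\le e^{-\Lambda-j-1}$. Thus $t_0\le e^{-\Lambda}$ would force $t_j\to0$, which is impossible. We conclude that $t_0>e^{-\Lambda}$, as required.
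\end{proof}

It remains to verify expansion. For an irreducible character $\chi$ of $G$, let
\[
\lambda_\chi=\E_A\,\E_{u\in A}\,\chi(u)/\chi(1).
\]
This is the expected relative dimension of the $A$-fixed subspace of the representation, so $0\le\lambda_\chi\le1$. Let $F_{\chi,\psi}$ denote the isotypic component of $F\in L^2(G^2)$ belonging to the pair $(\chi,\psi)$. The second part of the next lemma is the usual separation of small and large representations, as in \cite{Gowers}.

\begin{lemma}\label{spectral}
For every $F$,
\begin{equation}\label{minbound}
\langle F,TF\rangle\le\sum_{\chi,\psi}\min(\lambda_\chi,\lambda_\psi)\,\|F_{\chi,\psi}\|_2^2.
\end{equation}
Suppose further that $\sum_\chi\chi(1)^{-2}\le\zeta$, and that $\lambda_\chi\le\lambda$ whenever $\chi(1)>e^{\Lambda/16}$. Then every $W\subset G^2$ of density $t\le e^{-\Lambda}$ satisfies
\[
\langle1_W,T1_W\rangle\le(\zeta^2e^{-\Lambda/2}+\lambda)\,t.
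\]
\end{lemma}

\begin{proof}
Let $P_AF(x,y)=\E_{u\in A}F(xu,y)$ and $Q_AF(x,y)=\E_{v\in A}F(x,vy)$. These are commuting orthogonal projections that preserve each isotypic component, and $T=\E_AP_AQ_A$. So $T$ is bounded above, as a quadratic form, by both $\E_AP_A$ and $\E_AQ_A$. The latter operators are convolutions with a symmetric class function. By Schur's lemma they act on the $(\chi,\psi)$ component as the scalars $\lambda_\chi$ and $\lambda_\psi$, respectively. This proves \eqref{minbound}.

For $F=1_W$, Plancherel's formula gives $\|F_{\chi,\psi}\|_2^2\le\chi(1)^2\psi(1)^2t^2$. With $R=e^{\Lambda/16}$ we have $\sum_{\chi(1)\le R}\chi(1)^2\le\zeta R^4$. The pairs in which both degrees are at most $R$ therefore contribute at most $\zeta^2R^8t^2\le\zeta^2e^{-\Lambda/2}t$ to \eqref{minbound}. The other pairs contribute at most $\lambda t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cleaning}]
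We show that there are positive constants $r,c_0,\Lambda_0$ such that $G$ is $(r,\Lambda,\phi(\Lambda))$-expanding for every $\Lambda\ge\Lambda_0$, where
\[
\phi(\Lambda)=c_0\Lambda\quad\text{in cases (a) and (b)},\qquad\phi(\Lambda)=c_0\Lambda/\log\Lambda\quad\text{in case (c)}.
\]
The constants depend only on $M$ in case (a), only on $p$ in case (b), and are absolute in case (c).

This is enough. Take $\Lambda=C\log(1/\epsilon)$ in the first two cases and $\Lambda=C\log(1/\epsilon)\log\log(1/\epsilon)$ in the third. For $C$ large and all $j\ge0$, the number $\phi(\Lambda+j)$ exceeds both $2B_r\log(1/\epsilon)$ and $2B_r\log(j+2)$. So Lemma \ref{iterate} gives the required cleaning.

In checking expansion we may assume that $\Lambda\le2\log N$, since otherwise only the empty set has density at most $e^{-\Lambda}$. In particular, by taking $\Lambda_0$ large we may assume that $N$ is large.

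\medskip\noindent\emph{Case (a).} Let $G=H_1\times\dots\times H_n$ and $A=\langle h_1\rangle\times\dots\times\langle h_n\rangle$, where the $h_i\in H_i$ are independent and uniform. This subgroup is $M!$-admissible. A nontrivial irreducible representation of $H_i$ has dimension at most $M$, and some element of $H_i$ acts on it nontrivially. The expected relative dimension of the subspace fixed by $h_i$ is thus at most $\rho^2$, where $\rho=(1-M^{-2})^{1/2}$.

Write $|\chi|$ for the number of nontrivial factors of $\chi=\chi_1\otimes\dots\otimes\chi_n$. By independence, $\lambda_\chi\le\rho^{2|\chi|}$, and so $\min(\lambda_\chi,\lambda_\psi)\le\rho^{|\chi|+|\psi|}$. The right side is the eigenvalue of $N_\rho$ on the $(\chi,\psi)$ component, when $G^2$ is viewed as a product of $2n$ sets. By \eqref{minbound} and Theorem \ref{known}(i),
\[
\langle1_W,T1_W\rangle\le\langle1_W,N_\rho1_W\rangle\le t^{2/s}\le e^{-(2/s-1)\Lambda}\,t
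\]
for every $W$ of density $t\le e^{-\Lambda}$.

\medskip\noindent\emph{Case (b).} We use the notation of Theorem \ref{known}(ii). As $G$ has $O(D)$ irreducible characters, $\sum_\chi\chi(1)^{-2}=O(1)$. Every conjugacy class other than $\{1\}$ has at least $D$ elements, because $G$ permutes it nontrivially. Hence, for any $R\ge1$, only $O(R^2)$ elements lie in classes of size at most $R$. Indeed, for $R<D$ there is just one such element, and otherwise there are $O(DR)$.

Let $A$ be a uniformly random conjugate of an elementary abelian $p$-subgroup of order at least $N^c$. Taking $R=N^{c/4}$, we see that all but an $O(N^{-c/2})$ fraction of the elements of $A$ lie in classes of size greater than $N^{c/4}$. So for $\chi(1)>e^{\Lambda/16}$,
\[
\lambda_\chi\le\chi(1)^{-c^2/4}+O(N^{-c/2})=O(e^{-\Omega(\Lambda)}).
\]
Lemma \ref{spectral} now gives the desired expansion with $r=p$.

\medskip\noindent\emph{Case (c).} Here $r=2$, and the subgroup depends on $\Lambda$. By Lemma \ref{spectral} and Theorem \ref{known}(iii), it suffices to show that $\lambda_\chi\le 2e^{-\Omega(\Lambda/\log\Lambda)}$ whenever $\chi(1)>e^{\Lambda/16}$.

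Suppose first that $\Lambda\ge n^{1/4}$. Let $A$ be a uniformly random conjugate of the group generated by $\lfloor n/2\rfloor$ disjoint transpositions. Except with probability $e^{-\Omega(n)}$, a random element of $A$ has at most $3n/4$ fixed points. Therefore
\[
\lambda_\chi\le\chi(1)^{-\Omega(1/\log n)}+e^{-\Omega(n)}.
\]
Since $\Lambda\le2n\log n$ and $\log n\le4\log\Lambda$, both terms are at most $e^{-\Omega(\Lambda/\log\Lambda)}$.

Suppose next that $\Lambda<n^{1/4}$. Let $b$ be the power of two with $\sqrt n/2<b\le\sqrt n$, and take $m=\lfloor n/b\rfloor$ disjoint blocks of $b$ points. On each block let an elementary abelian group of order $b$ act regularly. Let $A$ be a uniformly random conjugate of the product of these $m$ groups.

A random element of $A$ fixes a given block pointwise with probability $1/b$, and otherwise has no fixed point in that block. With $k=\lceil n^{1/4}\rceil$, the probability that at least $k$ blocks are fixed pointwise is at most
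\[
\binom mk b^{-k}\le\frac{4^k}{k!}\le e^{-k}\le e^{-\Lambda}.
\]
Outside this event, the element has at most $kb\le2n^{3/4}$ fixed points. Thus $\lambda_\chi\le\chi(1)^{-\Omega(1)}+e^{-\Lambda}\le 2e^{-\Omega(\Lambda)}$. This completes the proof of Theorem \ref{cleaning}.
\end{proof}

\section{Proof of the upper bound}\label{upper}

We now prove the last assertion of Theorem \ref{main}. The example comes from three subgroups introduced by Cohn and Umans \cite{CU} in their work on matrix multiplication. We include a short proof of the property that we need.

Let $n=m(m+1)/2$, and let $S_n$ act on the triples of nonnegative integers with sum $m-1$. For $\ell=1,2,3$, let $H_\ell$ be the subgroup of permutations that preserve the $\ell$th coordinate of every triple. Any two of these subgroups intersect trivially, and each has order $L=1!\,2!\cdots m!$.

\begin{claim}\label{tpp}
If $h_\ell\in H_\ell$ and $h_1h_2h_3=1$, then $h_1=h_2=h_3=1$.
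\end{claim}

\begin{proof}
For a point $P=(i,j,k)$, write $h_3P=(i+t,j-t,k)$, where $t=t(P)$. The point $h_2h_3P=h_1^{-1}P$ has first coordinate $i$ and second coordinate $j-t$, so it equals $(i,j-t,k+t)$. Since $h_3$ permutes the points with any given value of $k$, the function $t$ sums to zero over those points. Hence $\sum_Pkt=0$. Since $h_2h_3$ is a permutation, $\sum_P(k+t)^2=\sum_Pk^2$. Together these give $\sum_Pt^2=0$. So $h_3$ and $h_2h_3$ are both the identity, and the claim follows.
\end{proof}

Take $X=H_1H_2$, $Y=H_2H_3$, and $Z=H_3H_1$, each of size $L^2$. By Claim \ref{tpp}, the triangles in $X\times Y\times Z$ are exactly the triples
\[
(h_1h_2^{-1},\,h_2h_3^{-1},\,h_3h_1^{-1}),\qquad h_\ell\in H_\ell.
\]
There are $L^3$ of them, and each element of $X$, $Y$, or $Z$ occurs in its position in exactly $L$. Destroying them all therefore takes at least $L^2$ deletions in total.

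By Stirling's formula, both $\log L^2$ and $\log n!$ equal $m^2\log m+O(m^2)$. So, with $N=n!$, there is an absolute constant $C_0>0$ such that
\[
e^{-C_0n}N\le L^2\le N.
\]
Given a small $\epsilon$, choose the largest $m$ with $e^{-C_0n}>3\epsilon$. Then $n=\Theta(\log(1/\epsilon))$, and deleting $\epsilon N$ elements from each set cannot destroy all the triangles. On the other hand, the number of triangles is at most
\[
N^{3/2}=e^{-\Theta(n\log n)}N^2<\epsilon^{c\log\log(1/\epsilon)}N^2
\]
for a suitable absolute constant $c>0$. This completes the proof of Theorem \ref{main}.

\section{Concluding remarks}

A cleaning handles longer equations with no further work. Suppose that $G$ has an $(\epsilon,\delta)$-cleaning, let $k\ge3$, and apply the cleaning $k-2$ times to each of $X_1,\dots,X_k$. Suppose that a solution of $x_1\cdots x_k=1$ survives. For $i=1,\dots,k-2$ in turn, resample $(x_i,x_{i+1},x_{i+2})$ uniformly among the triples with the same product. At each step, with probability at least $\delta$, the solution stays inside the sets that were cleaned one time fewer. The final solution is uniformly distributed over all solutions in $G^k$. Thus either $X_1\times\dots\times X_k$ has at least $\delta^{k-2}N^{k-1}$ solutions, or deleting $(k-2)\epsilon N$ elements from each set destroys all of them. This extends the polynomial bound of \cite{FLS}, with a weaker exponent, to the groups in cases (a) and (b).

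We have not determined the best exponents in Theorem \ref{main}. The dependence on $M$ in case (a) is necessary, since the optimal exponent for $\F_p^n$ grows like $\log p$ \cite{FL}. We do not know whether the dependence on $p$ in case (b) is necessary.

We also leave open whether a polynomial bound holds in all finite groups of a given exponent. Our method needs large abelian subgroups whose conjugates generate an expanding walk. In a free group of nilpotency class two and odd prime exponent, every abelian subgroup has cyclic image modulo the center, so this case appears to require a new idea.

\end{document}
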